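\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HH}{\mathbb H^{n+1}}
\newcommand{\RR}{\mathcal R}
\newcommand{\bn}{\bar\nabla}
\title{Asymptotic hyperbolicity and conformal infinity\\ from maximal volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We consider complete manifolds of dimension $n+1$ with $\Ric\ge-ng$ whose balls grow as fast as those of hyperbolic space, up to a constant factor. This includes every manifold with $\Ric\ge-ng$ and spectral bottom $\frac{n^2}{4}$. With no further assumption, we prove that such a manifold converges to hyperbolic space along almost every geodesic ray. We also solve the Dirichlet problem at infinity for bounded measurable data, and we represent all bounded harmonic functions when the spectral bottom is $\frac{n^2}{4}$. As an application, Wang's spectral characterization of closed hyperbolic manifolds extends to finite volume.

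If the metric is Einstein, we show that it has a measurable conformal infinity: the rescaled metrics of the distance spheres converge almost everywhere to a positive definite limit. No curvature decay, injectivity radius bound or finiteness of topology is assumed.
\end{abstract}

\section{Introduction}
Let $(X^{n+1},g)$ be a connected complete Riemannian manifold, where $n\ge2$. A metric with $\Ric=-ng$ is called conformally compact Einstein (CCE) if $X$ is the interior of a compact manifold with boundary $M$, and $x^2g$ extends to a sufficiently regular metric for a defining function $x$. For a suitable choice of $x$ one has, near $M$,
\begin{equation}\label{eq:normal}
 g=x^{-2}(dx^2+h_x),\qquad h_x\longrightarrow h\quad(x\to0).
\end{equation}
The class $[h]$ is the conformal infinity, and the sectional curvatures tend to $-1$ at $M$.

Much is known about the passage from the boundary to the interior. Write
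\[
 \lambda_{1,p}(X)=\inf_{0\ne u\in C_c^\infty(X)}\frac{\int_X|du|^p}{\int_X|u|^p},
 \qquad \lambda_1(X)=\lambda_{1,2}(X).
\]
If $[h]$ has nonnegative Yamabe constant, then $\lambda_1(X)=\frac{n^2}{4}$ by Lee~\cite{Lee}, and $\lambda_{1,p}(X)=(\frac np)^p$ by Hijazi--Montiel--Raulot~\cite{HMR}. Li--Qing--Shi~\cite{LQS} bounded the volume of balls from below in terms of a positive Yamabe constant. Jin~\cite{Jin} recently determined how the first Dirichlet eigenvalue of a large ball approaches $\lambda_1(X)$.

The values $\frac{n^2}{4}$ and $(\frac np)^p$ are the largest allowed by the inequality
\begin{equation}\label{eq:Ric}
 \Ric\ge-ng.
\end{equation}
This raises the converse question. \emph{If \eqref{eq:Ric} holds and the spectral bottom is maximal, must $X$ be asymptotically hyperbolic, and does it have a conformal infinity?}

There are answers in two special situations. If $\lambda_1(X)=\frac{n^2}{4}$ and $X$ has more than one end, then Li--Wang~\cite{LW2} proved that $X$ is a warped product. If instead $X$ is the universal cover of a closed manifold, then Wang~\cite{Wang} proved that $X=\HH$. Ledrappier--Wang~\cite{LeW} obtained the latter conclusion from maximal volume entropy, and Chen--Rong--Xu~\cite{CRX} made it quantitative. For a manifold with one end and no symmetry, Lee's theorem excludes any rigidity statement. Jin~\cite[Section 2.5]{Jin} found further examples, whose curvature tends to $-1$ only at a polynomial rate. The known constructions of a conformal boundary from interior data, such as those of Shi--Tian~\cite{ST}, Bahuaud--Gicquaud~\cite{BG} and Hu--Qing--Shi~\cite{HQS}, assume from the start that the curvature tends to $-1$ exponentially.

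We answer the question in an almost everywhere sense, under a weaker hypothesis. Let $V(R)$ be the volume of a ball of radius $R$ in $\HH$. By the Bishop--Gromov theorem, the relative volume function
\begin{equation}\label{eq:Theta}
 \Theta(q)=\lim_{R\to\infty}\frac{\Vol B(q,R)}{V(R)}\in[0,1]
\end{equation}
is well defined; see Jin--Yin~\cite{JY} for its use in geometric inequalities. It is either identically zero or everywhere positive. In the second case we say that $X$ has \emph{maximal volume growth}. This holds for every CCE manifold. It also holds whenever $\lambda_{1,p}(X)=(\frac np)^p$ for one $p\ge1$; see Li--Wang~\cite{LW1} for $p=2$ and Lemma~\ref{lem:growth} below.

Fix $o\in X$ and put $\rho=d(o,\cdot)$. Let $\Sigma$ be the unit sphere of $T_oX$, with its round probability measure $dv$, and let $\sigma_v(t)=\exp_o(tv)$. Denote by $J(t,v)$ the volume density in polar coordinates, set equal to zero beyond the cut point. The quotient $J/\sinh^nt$ is nonincreasing in $t$. Define
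\begin{equation}\label{eq:nu}
 j(v)=\lim_{t\to\infty}\frac{J(t,v)}{\sinh^nt}\in[0,1],\qquad
 d\nu=j\,dv,\qquad \RR=\{j>0\}.
\end{equation}
Then $\nu(\RR)=\Theta(o)$, and $\sigma_v$ is a ray for every $v\in\RR$. When $\Theta>0$, these rays fill a proportion of $B(o,R)$ which tends to one. The words ``almost every ray'' always refer to $\nu$.

\begin{theorem}\label{thm:AH}
Let $(X^{n+1},g)$ be connected and complete, with $\Ric\ge-ng$. Assume that $X$ has maximal volume growth, as is the case if $\lambda_1(X)=\frac{n^2}{4}$. Then, for almost every ray,
\[
 \lim_{t\to\infty}\Theta(\sigma_v(t))=1,
\]
and $(X,g,\sigma_v(t))$ converges to $\HH$ in the pointed Gromov--Hausdorff topology. If $\Ric=-ng$, the convergence is smooth.
\end{theorem}

In particular, $\sup_X\Theta$ is either $0$ or $1$ on every complete manifold satisfying \eqref{eq:Ric}. Noncollapsing along almost every ray is part of the conclusion. Recall that a manifold is parabolic if all its bounded subharmonic functions are constant. Every complete manifold of finite volume is parabolic.

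\begin{corollary}\label{cor:cover}
Let $N^{n+1}$ be a connected complete parabolic manifold with $\Ric\ge-ng$. If some Riemannian cover $X$ of $N$ has maximal volume growth, then $N$ has constant curvature $-1$. This applies when $\lambda_{1,p}(X)=(\frac np)^p$ for some $p\ge1$.
\end{corollary}

For closed $N$ this follows from \cite{Wang,LeW}. Here $N$ may have cusps and unbounded sectional curvature.

Our second result concerns harmonic functions. For $v\in\RR$ let
\[
 b_v(q)=\lim_{t\to\infty}\bigl(d(q,\sigma_v(t))-t\bigr)
\]
be the Busemann function. Put $\partial X=\{b_v:v\in\RR\}$, and denote the image of $\nu$ on $\partial X$ again by $\nu$.

\begin{theorem}\label{thm:Poisson}
Under the hypotheses of Theorem~\ref{thm:AH}, the measure $\nu$ on $\partial X$ has no atoms. For almost every $v$, the function $e^{-nb_v}$ has a least harmonic majorant $K_v$, which is a minimal positive harmonic function.
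\begin{enumerate}
\item[\textup{(i)}] For every $\varphi\in L^\infty(\partial X,\nu)$, the function
\[
 \mathcal P\varphi=\int_\RR\varphi(b_v)K_v\,d\nu(v)
\]
is harmonic, $\sup|\mathcal P\varphi|=\|\varphi\|_\infty$, and $\mathcal P\varphi(\sigma_v(t))\to\varphi(b_v)$ for almost every ray.
\item[\textup{(ii)}] If $\lambda_1(X)=\frac{n^2}{4}$, then every bounded harmonic function on $X$ equals $\mathcal P\varphi$ for a unique $\varphi$.
\end{enumerate}
\end{theorem}

Thus maximal volume growth forces the space of bounded harmonic functions to be infinite dimensional. In case \textup{(ii)}, $(\partial X,\nu)$ is the Poisson boundary.

The last result recovers the normal form \eqref{eq:normal}. Define tensors $h_t$ on $\Sigma$ by
\[
 \exp_o^*g=dt^2+\sinh^2t\;h_t.
\]
With $x=2e^{-t}$ this becomes $x^2\exp_o^*g=dx^2+(1-\frac{x^2}{4})^2h_t$.

\begin{theorem}\label{thm:Einstein}
Let $(X^{n+1},g)$ be connected and complete, with $\Ric=-ng$ and maximal volume growth. Let $W$ be its Weyl tensor. For almost every ray,
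\begin{equation}\label{eq:Weyl}
 \int_0^\infty\sup_{B(\sigma_v(t),1)}\bigl(|W|+|\nabla W|\bigr)^2\,dt<\infty,
\end{equation}
and $h_t(v)$ converges to a positive definite form $h_\infty(v)$ on $T_v\Sigma$, with $\sqrt{\det h_\infty}=j$. Consequently
\[
 x^2\exp_o^*g\longrightarrow dx^2+h_\infty\qquad\text{almost everywhere on }\RR\quad(x\to0).
\]
\end{theorem}

The convergence of $h_t$ is not a formal consequence of \eqref{eq:Weyl}. The derivative $\partial_th_t$ is only shown to be square integrable in $t$, and one needs cancellation between neighboring rays. The analogous question for Ricci-flat manifolds of Euclidean volume growth is the uniqueness of the tangent cone at infinity. Colding--Minicozzi~\cite{CM} proved this when one tangent cone has a smooth cross section. Theorem~\ref{thm:Einstein} has no corresponding regularity hypothesis.

\begin{remark}
\begin{enumerate}
\item The exceptional rays cannot be removed. The hyperbolic metric $dt^2+e^{2t}g_{\mathbb T^n}$ on $\mathbb R\times\mathbb T^n$ has spectral bottom $\frac{n^2}{4}$. The ray into its cusp has $j=1$, but $\Theta$ tends to zero along it.
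\item For a hyperbolic quotient, $\RR$ is the trace at infinity of the Dirichlet polyhedron. The relation between its measure and volume growth goes back to Sullivan~\cite{Sullivan}. For an infinitely generated Schottky group, $\RR$ can be nowhere dense and of positive measure. Hence one cannot expect the boundary in Theorem~\ref{thm:Einstein} to be a manifold.
\end{enumerate}
\end{remark}

The starting point of the proofs is that $\Theta$ is a bounded subharmonic function. In Section~\ref{sec:rays} we deduce that it has a positive limit along almost every ray. In Section~\ref{sec:AH} we show that $X$ is almost hyperbolic wherever $\Theta$ is almost a positive constant. The use of a measure on Busemann functions follows Ledrappier--Wang~\cite{LeW}, and the Bochner argument for positive harmonic functions follows Wang~\cite{Wang}. Those works average over a compact quotient, which is not available here. Section~\ref{sec:Einstein} proves Theorem~\ref{thm:Einstein} by a maximal estimate modeled on the martingale convergence theorem.

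\section{Harmonic functions and limits along rays}\label{sec:rays}
Throughout, $X$ is connected and complete and satisfies \eqref{eq:Ric}. Integrals on $X$ are taken with respect to the Riemannian volume unless another measure is shown. Laplacians of Lipschitz functions are understood as distributions.

\subsection{Volume growth and the boundary measure}
\begin{lemma}\label{lem:growth}
If $\lambda_{1,p}(X)=(\frac np)^p$ for some $1\le p<\infty$, then $\Theta>0$. If $\lambda_1(X)=\frac{n^2}{4}$, then every positive harmonic function $k$ satisfies
\[
 \liminf_{R\to\infty}e^{-nR}\int_{B(o,R)}k^2>0.
\]
\end{lemma}
\begin{proof}
For $R>2$ put $\psi=\min\{1,e^{-\frac np(\rho-1)}\}\min\{1,(R-\rho)_+\}$. Then $d\psi=0$ for $\rho<1$, $|d\psi|=\frac np\psi$ for $1<\rho<R-1$, and $|d\psi|^p\le Ce^{-nR}$ for $R-1<\rho<R$. Hence
\[
 0\le\int_X\Bigl(|d\psi|^p-\bigl(\tfrac np\bigr)^p\psi^p\Bigr)
 \le-\bigl(\tfrac np\bigr)^p\Vol B(o,1)+Ce^{-nR}\Vol B(o,R).
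\]
This proves the first assertion. For harmonic $k$ we have $\int|d(k\psi)|^2=\int k^2|d\psi|^2$. The same computation with $p=2$ and the weight $k^2$ gives the second.
\end{proof}

From now on we assume $\Theta>0$. Since $B(q',R+d(q,q'))\supset B(q,R)$, the function $\ln\Theta$ is $n$-Lipschitz. If a bounded continuous function $f$ has a limit $f^*(v)$ along almost every ray, then polar coordinates and dominated convergence give
\begin{equation}\label{eq:average}
 \lim_{R\to\infty}\frac1{V(R)}\int_{B(o,R)}f=\int_\RR f^*\,d\nu.
\end{equation}

Let $\mathcal B$ be the compact metrizable space of $1$-Lipschitz functions on $X$ modulo constants, with the topology of locally uniform convergence. For $q\in X$, let $\nu_q$ be the measure \eqref{eq:nu} on the unit sphere $\Sigma_q\subset T_qX$. Write $b_{q,w}$ for the Busemann function of the ray with initial vector $w\in\Sigma_q$.

\begin{lemma}\label{lem:base}
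For every $q\in X$ and every bounded Borel function $\Psi$ on $\mathcal B$,
\begin{equation}\label{eq:base}
 \int_\RR\Psi([b_v])\,e^{-nb_v(q)}\,d\nu(v)=\int_{\Sigma_q}\Psi([b_{q,w}])\,d\nu_q(w).
\end{equation}
In particular,
\begin{equation}\label{eq:Theta-formula}
 \Theta=\int_\RR e^{-nb_v}\,d\nu(v).
\end{equation}
\end{lemma}
\begin{proof}
It suffices to treat continuous $\Psi$. For $s>n$ consider
\[
 \frac{s-n}{|\mathbb S^n|}\int_X\Psi([d(\cdot,y)])\,e^{-sd(q,y)}\,dy.
\]
In polar coordinates about $o$ this equals
\[
 \int_\Sigma\int_0^\infty\Bigl[\Psi([d(\cdot,\sigma_v(t))])\,e^{-s(d(q,\sigma_v(t))-t)}\,e^{-nt}J(t,v)\Bigr](s-n)e^{-(s-n)t}\,dt\,dv.
\]
The bracket is bounded. As $t\to\infty$ and $s\downarrow n$, it tends to $2^{-n}\Psi([b_v])e^{-nb_v(q)}j(v)$ on $\RR$ and to zero off $\RR$. So the limit as $s\downarrow n$ is $2^{-n}$ times the left side of \eqref{eq:base}. Polar coordinates about $q$ give $2^{-n}$ times the right side.
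\end{proof}

We have $|\nabla b_v|=1$ almost everywhere. By Laplacian comparison, $m_v=n-\Delta b_v$ is a nonnegative Radon measure. Therefore
\begin{equation}\label{eq:subharmonic}
 \Delta e^{-nb_v}=ne^{-nb_v}m_v\ge0,\qquad
 \Delta\Theta=n\int_\RR e^{-nb_v}m_v\,d\nu(v)\ge0.
\end{equation}

\subsection{The Poisson kernel}
Let $\Omega_i\nearrow X$ be a smooth relatively compact exhaustion. Let $K_{v,i}$ be harmonic in $\Omega_i$ with boundary values $e^{-nb_v}$. By \eqref{eq:subharmonic}, $K_{v,i}$ increases with $i$. Its limit $K_v$ is either identically infinite or the least harmonic majorant of $e^{-nb_v}$. The function $\int K_{v,i}\,d\nu$ is harmonic in $\Omega_i$ with boundary values $\Theta\le1$. Hence
\begin{equation}\label{eq:H}
 H=\int_\RR K_v\,d\nu(v)\le1
\end{equation}
is the least harmonic majorant of $\Theta$, and $K_v$ is finite for almost every $v$. We discard the other directions. Since $K_v(\sigma_v(t))\ge e^{nt}$, the positive harmonic function $K_v$ is not constant. So $X$ is not parabolic.

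We use the sharp form of Yau's gradient estimate~\cite[Lemma 2.1]{LW2}: under \eqref{eq:Ric}, every positive harmonic function $k$ on $X$ satisfies
\begin{equation}\label{eq:Yau}
 |\nabla\ln k|\le n.
\end{equation}

\begin{lemma}\label{lem:minimal}
The function $K_v$ is minimal. That is, every harmonic function $k$ with $0\le k\le K_v$ is a multiple of $K_v$.
\end{lemma}
\begin{proof}
For a harmonic function $k\ge0$, \eqref{eq:Yau} shows that $e^{-nt}k(\sigma_v(t))$ is nonincreasing. Let $a(k)$ be its limit. Letting $t\to\infty$ in $k(q)\ge k(\sigma_v(t))e^{-nd(q,\sigma_v(t))}$ gives $k\ge a(k)e^{-nb_v}$. Hence
\[
 k\ge a(k)K_v.
\]
Taking $k=K_v$ gives $a(K_v)\le1$, and so $a(K_v)=1$. If $0\le k\le K_v$, we also obtain $K_v-k\ge(1-a(k))K_v$. Thus $k=a(k)K_v$.
\end{proof}

\subsection{Nontangential limits}
We recall the part of Martin's theory that we need; see Ancona~\cite{Ancona} and Gowrisankaran~\cite{Gow}. A \emph{potential} is a nonnegative superharmonic function whose greatest harmonic minorant is zero. Thus $K_v-e^{-nb_v}$ and $H-\Theta$ are potentials. A set is \emph{thin} at a minimal function $K$ if some potential dominates $K$ on it. A function $f$ has \emph{fine limit} $a$ at $K$ if $\{|f-a|>\varepsilon\}$ is thin at $K$ for every $\varepsilon>0$.

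The Fatou--Na\"im--Doob theorem is the following statement. Let $k=\int K\,d\mu(K)$ be the representation of a positive harmonic function by normalized minimal functions, and let $s\ge0$ be superharmonic. Then $s/k$ has a finite fine limit at $\mu$-almost every $K$. The limit is zero if $s$ is a potential, and it is $\varphi(K)$ if $s=\int\varphi K\,d\mu$.

We say that $q_i\to v$ \emph{nontangentially} if $d(q_i,\sigma_v(t_i))$ is bounded for some $t_i\to\infty$. Let
\[
 G_0(r)=\frac1{|\mathbb S^n|}\int_r^\infty\frac{dt}{\sinh^nt}
\]
be the Green function of $\HH$. By Laplacian comparison, $G_0(d(q,\cdot))$ is subharmonic on $X\setminus\{q\}$. The maximum principle then gives, for the minimal Green function $G$ of $X$,
\begin{equation}\label{eq:Green}
 G(o,\cdot)\ge G_0(\rho)\ge ce^{-n\rho}.
\end{equation}

\begin{lemma}\label{lem:fine}
If a Lipschitz function $f$ has fine limit $a$ at $K_v$, then $f(q_i)\to a$ whenever $q_i\to v$ nontangentially.
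\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence, there are $r,\varepsilon>0$ such that $|f-a|>\varepsilon$ on all the balls $\overline B(q_i,r)$. Some potential $s$ dominates $K_v$ on these balls. Since $K_v\ge e^{-nb_v}$, we have $s\ge ce^{nt_i}$ on $\overline B(q_i,r)$. The maximum principle outside this ball gives, for fixed $q$ and large $i$,
\[
 s(q)\ge ce^{nt_i}\frac{G_0(d(q,q_i))}{G_0(r)}\ge c'e^{-n(d(q,\sigma_v(t_i))-t_i)}.
\]
Here $c'>0$ is independent of $q$ and $i$. Hence $s\ge c'e^{-nb_v}$. The maximum principle on $\Omega_i$ gives $s\ge c'K_{v,i}$, and so $s\ge c'K_v$. This is impossible for a potential.
\end{proof}

\begin{proposition}\label{prop:limits}
For almost every $v$ there is $\ell(v)\in(0,1]$ such that both $\Theta$ and $H$ have nontangential limit $\ell(v)$ at $v$. Moreover, if $K_v$ and $K_w$ are proportional, then $b_v=b_w$.
\end{proposition}
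\begin{proof}
By Lemma~\ref{lem:minimal}, \eqref{eq:H} is the representation of $H$ by minimal functions, up to normalization. We apply the Fatou--Na\"im--Doob theorem with $k=H$. The choice $s=1$ shows that $H$ has a positive fine limit $\ell(v)$ at almost every $K_v$. The choice $s=H-\Theta$ shows that $\Theta$ has the same fine limit. Both functions are Lipschitz, so Lemma~\ref{lem:fine} applies.

Next take $k=K_v$ and $s=K_v-e^{-nb_v}$. It follows that the Lipschitz function $nb_v+\ln K_v$ has fine limit zero at $K_v$. Suppose that $K_v=cK_w$. Then $b_v-b_w$ has fine limit $a=-\frac1n\ln c$ at $K_w$, so $b_v(\sigma_w(t))+t\to a$. Letting $t\to\infty$ in $b_v(q)\le d(q,\sigma_w(t))+b_v(\sigma_w(t))$ gives $b_v\le b_w+a$. By symmetry $b_w\le b_v-a$. Both functions vanish at $o$, so $a=0$ and $b_v=b_w$.
\end{proof}

\section{Proof of asymptotic hyperbolicity}\label{sec:AH}
We use the following results of Cheeger--Colding, Colding and Anderson. The constants depend only on $n$ and $L$.
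\begin{enumerate}
\item[(a)] For each $q$ and $L\ge1$ there is a smooth cutoff $0\le\zeta\le1$, equal to one on $B(q,L)$ and supported in $B(q,2L)$, with $|\nabla\zeta|+|\Delta\zeta|\le C$~\cite[Theorem 6.33]{CC96}.
\item[(b)] The segment inequality~\cite[Theorem 2.11]{CC96}: for $f\ge0$ and minimizing geodesics $\gamma_{yz}$,
\[
 \iint_{B(q,L)\times B(q,L)}\int_{\gamma_{yz}}f\,ds\,dy\,dz\le C\int_{B(q,2L)}f.
\]
\item[(c)] Along a noncollapsed pointed Gromov--Hausdorff convergent sequence satisfying \eqref{eq:Ric}, the volume measures converge to the Hausdorff measure $\mathcal H^{n+1}$. At a dense set of points $z$ of the limit, $\mathcal H^{n+1}(B(z,r))/V(r)\to1$ as $r\to0$. If $\Vol B(q_i,L)\to V(L)$ for all $L$, then the limit is $\HH$, and for Einstein metrics the convergence is smooth~\cite{Colding,CC97,Anderson}.
\end{enumerate}

\subsection{Regions of almost constant relative volume}
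\begin{proposition}\label{prop:rigid}
Let $q_i\in X$ and $\ell>0$. Suppose that $\Theta$ and $H$ tend to $\ell$ uniformly on $B(q_i,L)$ for every $L$. Then $\Vol B(q_i,L)\to V(L)$ for every $L$.
\end{proposition}
\begin{proof}
Write $B_L=B(q_i,L)$. Constants may depend on $L$ and $\ell$, but not on $i$ or $v$. Introduce the probability measures and functions
\[
 d\pi_i=\frac{K_v(q_i)}{H(q_i)}\,d\nu(v),\qquad
 \beta_v=-\frac1n\ln K_v,\qquad c_v=|\nabla\beta_v|^2.
\]
Then $\Delta\beta_v=nc_v$, and $c_v\le1$ by \eqref{eq:Yau}. We omit the index $v$ in pointwise computations.

\emph{Step 1. The gradient estimate is almost an equality.}
The function $w_v=b_v-\beta_v$ is nonnegative and $2$-Lipschitz, and
\[
 \int_\RR(1-e^{-nw_v})K_v\,d\nu=H-\Theta.
\]
On $B_L$ we have $K_v\ge e^{-nL}K_v(q_i)$. Hence $w_v\to0$ in $\pi_i$-probability at each point of $B_L$, uniformly in the point. The size of an $\varepsilon$-net of $B_L$ is bounded independently of $i$. It follows that $\sup_{B_L}w_v\to0$ in $\pi_i$-probability, for every $L$.

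Let $\zeta$ be as in (a). We have $1-c=\langle\nabla w,\nabla(b+\beta)\rangle$ almost everywhere, and $-\Delta(b+\beta)\le m$. Also $\int\zeta\,dm=\int(n\zeta+\langle\nabla\zeta,\nabla b\rangle)\le C$. Integration by parts gives
\[
 \int\zeta(1-c)\le\int\zeta w\,dm-\int w\langle\nabla\zeta,\nabla(b+\beta)\rangle\le C\sup_{B_{2L}}w.
\]
The left side is bounded, so
\begin{equation}\label{eq:c-small}
 \int_\RR\int_{B_L}(1-c_v)\,d\pi_i(v)\longrightarrow0\qquad\text{for every }L.
\end{equation}

\emph{Step 2. The Hessian.}
Put $S=\nabla^2\beta+d\beta\otimes d\beta-cg$. Then $\tr S=0$ and $\nabla c=2S(\nabla\beta)$. Therefore
\[
 |\nabla^2\beta|^2=|S|^2-\langle\nabla c,\nabla\beta\rangle+nc^2.
\]
Bochner's formula and \eqref{eq:Ric} yield
\[
 |S|^2\le\tfrac12\Delta c-(n-1)\langle\nabla c,\nabla\beta\rangle+nc(1-c).
\]
We multiply by $\zeta$ and move the derivatives off $c-1$. This gives $\int_{B_L}|S|^2\le C\int_{B_{2L}}(1-c)$. Let $U_v=e^{\beta_v-\beta_v(q_i)}$, so that $e^{-L}\le U_v\le e^L$ on $B_L$. Since $\nabla^2U-Ug=U(S+(c-1)g)$, we conclude from \eqref{eq:c-small} that
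\begin{equation}\label{eq:E-small}
 \mathcal E_i:=\int_\RR|\nabla^2U_v-U_vg|\,d\pi_i(v)
 \qquad\text{satisfies}\qquad\int_{B_L}\mathcal E_i\longrightarrow0.
\end{equation}

\emph{Step 3. Recovering the distance function.}
We have $\int U_v^{-n}\,d\pi_i=H/H(q_i)$. This harmonic function tends to one uniformly on each $B_L$. By the local Cheng--Yau estimate, its gradient tends to zero uniformly on each $B_L$. Thus
\begin{equation}\label{eq:balance}
 \int_\RR U_v^{-n}\,d\pi_i\to1,\qquad \int_\RR U_v^{-n-1}\nabla U_v\,d\pi_i\to0.
\end{equation}
Define
\[
 \Phi_i(y,z)=\int_\RR U_v(y)^{-n-1}U_v(z)\,d\pi_i(v).
\]
Let $\gamma$ be a unit speed minimizing geodesic from $y$ to $z$, where $y,z\in B_L$, and let $d$ be its length. The equation $(U\circ\gamma)''-U\circ\gamma=(\nabla^2U-Ug)(\gamma',\gamma')$ gives
\[
 \bigl|U(z)-U(y)\cosh d-\langle\nabla U(y),\gamma'(0)\rangle\sinh d\bigr|
 \le C\int_\gamma|\nabla^2U-Ug|.
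\]
We multiply by $U(y)^{-n-1}$, integrate against $\pi_i$ and use \eqref{eq:balance}:
\[
 |\Phi_i(y,z)-\cosh d(y,z)|\le o(1)+C\int_\gamma\mathcal E_i.
\]
By (b) and \eqref{eq:E-small}, the left side tends to zero in $L^1(B_L\times B_L)$. It is uniformly Lipschitz, and $\Vol B(y,r)\ge\frac\ell2V(r)$ for $y\in B_L$ and large $i$. Since $L$ is arbitrary,
\begin{equation}\label{eq:cosh}
 \sup_{B_L\times B_L}|\Phi_i-\cosh d|\longrightarrow0\qquad\text{for every }L.
\end{equation}

\emph{Step 4. Equality in the volume comparison.}
Fix $y_i$ at bounded distance from $q_i$, and put $d_i=d(y_i,\cdot)$. The measure $\kappa_i=(n+1)\cosh d_i-\Delta\cosh d_i$ is nonnegative by Laplacian comparison. By \eqref{eq:E-small}, $(\Delta-n-1)\Phi_i(y_i,\cdot)\to0$ in $L^1(B_L)$. Together with \eqref{eq:cosh}, this gives
\[
 \int\zeta\,d\kappa_i=\int\bigl((n+1)\zeta-\Delta\zeta\bigr)\cosh d_i\longrightarrow0.
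\]
Let $I_i(r)=\int_{B(y_i,r)}\cosh d_i$. For almost every $r$ we have $\kappa_i(B(y_i,r))=(n+1)I_i-I_i'\tanh r$. Consequently
\[
 \frac d{dr}\ln\frac{I_i(r)}{\sinh^{n+1}r}=-\coth r\,\frac{\kappa_i(B(y_i,r))}{I_i(r)}\longrightarrow0,
\]
uniformly on compact subsets of $(0,\infty)$.

Let $Z$ be any subsequential pointed limit of $(X,q_i)$. It is noncollapsed. For every $z\in Z$, the integral of $\cosh d(z,\cdot)$ over $B(z,r)$ is a constant multiple of $\sinh^{n+1}r$. Equivalently, $\mathcal H^{n+1}(B(z,r))/V(r)$ is independent of $r$. By (c), this ratio equals one for a dense set of $z$, and hence for all $z$. Volume convergence completes the proof.
\end{proof}

\subsection{The value of the limit}
\begin{proof}[Proof of Theorem~\ref{thm:AH}]
Propositions~\ref{prop:limits} and~\ref{prop:rigid}, together with (c), show that $(X,\sigma_v(t))\to\HH$ for almost every ray. The convergence is smooth in the Einstein case. It remains to prove that $\ell=1$ almost everywhere.

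By \eqref{eq:average} and \eqref{eq:Theta-formula},
\begin{equation}\label{eq:double}
 \int_\RR\ell\,d\nu=\lim_{R\to\infty}\int_\RR\Bigl(\frac1{V(R)}\int_{B(o,R)}e^{-nb_v}\Bigr)d\nu(v).
\end{equation}
Fix $s>0$. For $R>s$ we have $B(\sigma_v(R-s),s)\subset B(o,R)$ and $b_v\le d(\cdot,\sigma_v(R+s))-R-s$. Let $\sigma$ be a geodesic line in $\HH$. For almost every ray, the convergence to $\HH$ and the convergence of volumes give
\[
 \liminf_{R\to\infty}e^{-nR}\int_{B(o,R)}e^{-nb_v}
 \ge\int_{B(\sigma(-s),s)}e^{-n(d(\cdot,\sigma(s))-s)}.
\]
As $s\to\infty$, the right side increases to the integral of $e^{-nb}$ over the horoball $\bigcup_sB(\sigma(-s),s)$. Here $b$ is the Busemann function of $\sigma$. The function $e^{-nb}$ is harmonic on $\HH$, so its integral over $B(\sigma(-R),R)$ equals $e^{-nR}V(R)$. The integral over the horoball is therefore $\lim_{R\to\infty}e^{-nR}V(R)$.

We conclude that the expression in parentheses in \eqref{eq:double} has lower limit at least one. Fatou's lemma gives $\int\ell\,d\nu\ge\nu(\RR)$. Since $\ell\le1$, we have $\ell=1$ almost everywhere.
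\end{proof}

\subsection{Coverings and bounded harmonic functions}
\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Passing to a cover does not decrease the volume of balls. So we may assume that $X$ is the universal cover. The function $\Theta$ is invariant under isometries. By \eqref{eq:subharmonic}, it descends to a bounded subharmonic function on $N$, and is therefore constant. Theorem~\ref{thm:AH} gives $\Theta\equiv1$. The equality case of Bishop's theorem shows that $X=\HH$. The last assertion follows from Lemma~\ref{lem:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Poisson}]
An atom at $b_v$ would give $\Theta\ge ce^{-nb_v}$, which contradicts $\Theta\le1$. The assertions about $K_v$ were proved in Section~\ref{sec:rays}.

By Proposition~\ref{prop:limits}, the Borel map $b_v\mapsto K_v/K_v(o)$ is injective. We may thus regard $\varphi$ as a function on the set of normalized minimal functions. The function $\mathcal P\varphi$ is harmonic, and $|\mathcal P\varphi|\le\|\varphi\|_\infty H\le\|\varphi\|_\infty$. It is Lipschitz by \eqref{eq:Yau}. By the Fatou--Na\"im--Doob theorem, $\mathcal P\varphi/H$ has fine limit $\varphi(b_v)$ almost everywhere. Since $\ell=1$, Lemma~\ref{lem:fine} proves \textup{(i)}.

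Now assume $\lambda_1(X)=\frac{n^2}{4}$. The harmonic function $k=1-H\ge0$ tends to zero along almost every ray. By \eqref{eq:average}, $e^{-nR}\int_{B(o,R)}k^2\to0$. Lemma~\ref{lem:growth} forces $k=0$, so \eqref{eq:H} is the Martin representation of the constant function $1$. If $f$ is harmonic and $0\le f\le1$, the representing measures of $f$ and $1-f$ add up to that of $1$, by uniqueness of the representation. Hence $f=\mathcal P\varphi$ with $0\le\varphi\le1$. Uniqueness of $\varphi$ follows from \textup{(i)}.
\end{proof}

\section{Proof of the existence of a conformal infinity}\label{sec:Einstein}
In this section $\Ric=-ng$. The curvature tensor is then the sum of $W$ and the tensor of constant curvature $-1$. Put
\[
 \alpha_v(t)=\sup_{B(\sigma_v(t),1)}\bigl(|W|+|\nabla W|\bigr).
\]
By Theorem~\ref{thm:AH}, $\alpha_v(t)\to0$ for almost every ray.

\subsection{Square integrability of the Weyl tensor}
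\begin{lemma}\label{lem:Weyl}
For almost every ray and all sufficiently large $t$,
\begin{equation}\label{eq:Weyl-local}
 \alpha_v(t)^2\le C(n)\,(\Delta\Theta)\bigl(B(\sigma_v(t),6)\bigr).
\end{equation}
Consequently, \eqref{eq:Weyl} holds.
\end{lemma}
\begin{proof}
Write $q_0=\sigma_v(t)$ and $B_r=B(q_0,r)$. For large $t$, the ball $B_7$ is smoothly close to a hyperbolic ball, and $\Theta\ge\frac12$ and $|W|\le1$ on it. The constants in the elliptic estimates below therefore depend only on $n$.

Let $b=b_w$ be any element of $\partial X$, with $m=n-\Delta b$. The function $U=e^{b-b(q_0)}$ satisfies $|\nabla U|=U$ almost everywhere and $\Delta U=(n+1)U-Um$. Let $\widetilde U$ solve $\Delta\widetilde U=(n+1)\widetilde U$ in $B_6$, with the boundary values of $U$. It is bounded, and its derivatives are bounded on $B_5$. The standard bounds for the Dirichlet Green function give
\begin{equation}\label{eq:replacement}
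 \|U-\widetilde U\|_{W^{1,1}(B_6)}\le Cm(B_6).
\end{equation}
Put $Q=|\nabla\widetilde U|^2-\widetilde U^2$ and $E=\nabla^2\widetilde U-\widetilde Ug$. Then $\|Q\|_{L^1(B_5)}\le Cm(B_6)$ by \eqref{eq:replacement}, and Bochner's formula gives $\Delta Q=2|E|^2$. Hence $\int_{B_4}|E|^2\le Cm(B_6)$.

On an Einstein manifold, the Hessian intertwines the scalar Laplacian with the Lichnerowicz Laplacian. So $E$ solves a linear homogeneous elliptic system, and $\sup_{B_3}|\nabla E|^2\le Cm(B_6)$. By the Ricci identity, $\nabla_iE_{jk}-\nabla_jE_{ik}$ equals $W_{ijkl}\nabla^l\widetilde U$ up to sign. Let $\iota_YW$ denote the contraction of $W$ with a vector $Y$. Using \eqref{eq:replacement} and the boundedness of $\nabla(U-\widetilde U)$ on $B_3$, we obtain
\[
 \int_{B_3}|\iota_{\nabla b_w}W|^2\le Cm_w(B_6).
\]
On $B_6$, the function $e^{-nb_w}$ is comparable to its value at $q_0$. We multiply by this value, integrate against $d\nu(w)$ and use \eqref{eq:subharmonic}:
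\begin{equation}\label{eq:Weyl-average}
 \int_{B_3}\int_\RR|\iota_{\nabla b_w(q)}W|^2e^{-nb_w(q)}\,d\nu(w)\,dq\le C(\Delta\Theta)(B_6).
\end{equation}

For almost every $q$, almost every $b_w$ is differentiable at $q$. If the Busemann function of a ray starting at $q$ is differentiable at $q$, its gradient is minus the initial vector. By Lemma~\ref{lem:base}, the inner integral in \eqref{eq:Weyl-average} therefore equals $\int_{\Sigma_q}|\iota_YW|^2\,d\nu_q(Y)$. The measure $\nu_q$ is dominated by the round probability measure and has mass $\Theta(q)\ge\frac12$. Thus $\int\langle Y,e\rangle^2\,d\nu_q(Y)\ge c(n)$ for every unit vector $e$. The nonnegative quadratic form $|\iota_YW|^2$ has trace $|W|^2$, so the inner integral is at least $c(n)|W(q)|^2$.

We have proved that $\int_{B_3}|W|^2\le C(\Delta\Theta)(B_6)$. The elliptic equation $\Delta W=\mathrm{Rm}*W$ now gives \eqref{eq:Weyl-local}.

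For $t\ge1$ we have $j(v)\le Ce^{-nt}J(t,v)$. Hence, for every $q\in X$,
\[
 \int_\RR\bigl|\{t\ge1:\sigma_v(t)\in B(q,6)\}\bigr|\,d\nu(v)
 \le C\int_{B(q,6)}e^{-n\rho}\le Ce^{-n\rho(q)}.
\]
Fubini's theorem, \eqref{eq:Green} and the Riesz representation of the potential $H-\Theta$ give
\[
 \int_\RR\int_1^\infty(\Delta\Theta)\bigl(B(\sigma_v(t),6)\bigr)\,dt\,d\nu
 \le C\int_XG(o,\cdot)\,d(\Delta\Theta)=C\bigl(H(o)-\Theta(o)\bigr)<\infty.
\]
Together with \eqref{eq:Weyl-local}, this proves \eqref{eq:Weyl}.
\end{proof}

\subsection{Estimates near a compact set of rays}
Let $\gamma_t=\sinh^2t\,h_t$. This is a smooth nonnegative tensor on all of $\Sigma$, whether or not the geodesics minimize. Where it is nondegenerate, write $\frac12\gamma_t^{-1}\partial_t\gamma_t=I+A$, and let $\bn$ be its Levi-Civita connection. Norms on $\Sigma$ are taken with respect to $\gamma_t$. Put $W_t=W(\cdot,\partial_t)\partial_t$. The Riccati equation and its trace are
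\begin{equation}\label{eq:Riccati}
 \partial_tA+2A+A^2=-W_t,\qquad \partial_t\tr A+2\tr A=-|A|^2.
\end{equation}
In particular,
\begin{equation}\label{eq:A-ineq}
 \partial_t|A|\le-2|A|+|A|^2+|W|.
\end{equation}

For $v\in\RR$, the function $\partial_t\ln(J/\sinh^nt)=\tr A+n-n\coth t$ is nonpositive and integrable on $[1,\infty)$. So $\tr A$ is integrable. Integrating the second equation in \eqref{eq:Riccati} up to times at which $\tr A\to0$ gives $\int_1^\infty|A|^2\,dt<\infty$. By \eqref{eq:A-ineq}, $A(t,v)\to0$ whenever $\alpha_v(t)\to0$.

By Egorov's theorem, $\RR$ is covered up to a null set by countably many compact subsets $F$, each contained in a coordinate chart, on which
\begin{equation}\label{eq:uniform}
 \sup_{v\in F}\Bigl(|A(t,v)|+\alpha_v(t)+\int_t^\infty\alpha_v(s)^2\,ds\Bigr)\longrightarrow0
 \qquad(t\to\infty).
\end{equation}
Fix one such $F$ and a small constant $\delta=\delta(n)>0$. Choose $T$ so that the supremum in \eqref{eq:uniform} is at most $\frac\delta2$ for $t\ge T$. Choose a compact neighborhood $\mathcal O$ of $F$ in the chart on which $\gamma_T$ is nondegenerate and $|A(T,\cdot)|\le\delta$. Finally, choose $r\in(0,1)$ so that every curve starting in $F$ with $\gamma_T$-length less than $r$ stays in the interior of $\mathcal O$. Constants may now depend on these choices.

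Let $D(t,v)$ be the infimum of the $\gamma_t$-lengths of curves from $F$ to $v$. We work on the region
\[
 \Omega=\{(t,v):t\ge T,\ D(t,v)<r\},
\]
which plays the role of the sawtooth domain in the classical local Fatou theorem~\cite{Stein}.

Let $c$ be a curve from $v'\in F$ to $v$, with $\gamma_t$-length less than $r$. We claim that, along $c$ and for $T\le s\le t$, the tensor $\gamma_s$ is nondegenerate and $|A|\le\delta$. Suppose that this holds, with $2\delta$ in place of $\delta$, on an initial arc of $c$. The $\gamma_s$-length of the arc then increases with $s$, and so it is less than $r$ for $T\le s\le t$. Hence the arc lies in $\mathcal O$, and its image at time $s$ lies in $B(\sigma_{v'}(s),1)$. There $|W|\le\delta$, and \eqref{eq:A-ineq} improves the bound to $|A|\le\delta$. The claim follows by continuity along $c$.

Thus, if $(t,v)\in\Omega$, then $[T,t]\times\{v\}\subset\Omega$, and there is $v'\in F$ such that
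\begin{equation}\label{eq:shadow}
 (|W|+|\nabla W|)(\sigma_v(s))\le\alpha_{v'}(s)\qquad(T\le s\le t).
\end{equation}
On $\Omega$, the length of a tangent vector grows in $t$ at an exponential rate between $1-\delta$ and $1+\delta$. It follows that $D$ is locally Lipschitz on $\Omega$, with $|\bn D|\le1$ and $\partial_tD\ge\frac12D$ almost everywhere. Let $\eta$ be smooth and nonincreasing, equal to one on $[0,\frac14]$ and to zero on $[\frac12,\infty)$. The cutoff $\chi=\eta(D/r)$ is locally Lipschitz on $[T,\infty)\times\Sigma$, is supported in $\Omega$, and satisfies
\begin{equation}\label{eq:chi}
 \chi=1\ \text{ on }[T,\infty)\times F,\qquad
 \partial_t\chi\le0,\qquad |\bn\chi|\le C\,|\partial_t\chi|.
\end{equation}

On $\Omega$ define
\[
 a(t,v)=e^{-\frac{t-T}2}+\int_T^te^{-\frac{t-s}2}(|W|+|\nabla W|)(\sigma_v(s))\,ds.
\]
Then
\begin{equation}\label{eq:slow}
 a(s,v)\le e^{\frac{t-s}2}a(t,v)\qquad(T\le s\le t).
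\end{equation}
By \eqref{eq:uniform}, \eqref{eq:shadow} and Young's convolution inequality,
\begin{equation}\label{eq:epsilon}
 \varepsilon(\tau):=\sup_{(t,v)\in\Omega,\ t\ge\tau}
 \Bigl(a(t,v)^2+\int_\tau^ta(s,v)^2\,ds\Bigr)\longrightarrow0\qquad(\tau\to\infty).
\end{equation}

\begin{lemma}\label{lem:divergence}
Let $y$ be a nonzero linear function of the coordinates of the chart. Put
\[
 e=\frac{\bn y}{|\bn y|},\qquad
 \varphi=\ln\bigl(e^{2t}|\bn y|^2\bigr)-\frac2n\langle Ae,e\rangle.
\]
There are a vector field $Z$ tangent to $\Sigma$ and a function $f$ such that, on $\Omega$,
\begin{equation}\label{eq:divergence}
 \partial_t\varphi=\dv_0Z+f,\qquad |Z|+|\bn\varphi|\le Ca,\qquad |f|\le Ca^2.
\end{equation}
Here $\dv_0$ is the divergence with respect to the fixed measure $dv$.
\end{lemma}
\begin{proof}
By \eqref{eq:A-ineq}, $\partial_t|A|\le-|A|+|W|$, so $|A|\le Ca$. The second equation in \eqref{eq:Riccati} and \eqref{eq:slow} then give $|\tr A|\le Ca^2$.

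The $t$-derivative of the Christoffel symbols of $\gamma_t$ is a linear combination of components of $\bn A$. Also $|\bn W_t|\le C(n)(|W|+|\nabla W|)$, since $A$ is bounded. Differentiating \eqref{eq:Riccati} therefore gives
\[
 \partial_t|\bn A|\le-(3-C(n)\delta)|\bn A|+C(|W|+|\nabla W|).
\]
Hence $|\bn A|\le Ca$.

Let $\bar J$ be the density of the volume measure of $\gamma_t$ with respect to $dv$. We have $\partial_t\,d\ln\bar J=d\tr A$ and $|\partial_t(\bn^2y)|\le C|\bn A||\bn y|$. The change of the metric multiplies the norm of a covariant $k$-tensor at the rate $-k+O(\delta)$. Thus each of the functions
\[
 u=|\bn\ln\bar J|,\qquad u=\frac{|\bn^2y|}{|\bn y|}
\]
satisfies $\partial_tu\le-\frac34u+Ca$, provided $\delta$ is small. Their values at time $T$ are bounded on $\mathcal O$. By \eqref{eq:slow}, $u\le Ca$. In particular,
\[
 |\bn e|+|\bn\varphi|+|\bn\ln\bar J|\le Ca.
\]

Since $\partial_t\bn y=-2(I+A)\bn y$, we find
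\[
 \partial_t\ln\bigl(e^{2t}|\bn y|^2\bigr)=-2\langle Ae,e\rangle,\qquad
 \partial_t\langle Ae,e\rangle=\langle(\partial_tA)e,e\rangle+O(a^2).
\]
The Gauss equation, the Einstein equation and \eqref{eq:Riccati} give the Ricci endomorphism of $\gamma_t$:
\begin{align*}
 \Ric_{\gamma_t}&=-nI+(I-W_t)+(n+\tr A)(I+A)-(I+A)^2\\
 &=\partial_tA+nA+(\tr A)(I+A).
\end{align*}
Therefore
\[
 \partial_t\varphi=-\frac2n\Ric_{\gamma_t}(e,e)+O(a^2).
\]
For any vector field $e$ one has
\[
 \Ric_{\gamma_t}(e,e)=\dv\bigl(\bn_ee-(\dv e)e\bigr)+(\dv e)^2-\tr(\bn e\circ\bn e),
\]
where $\dv$ refers to $\gamma_t$. The last two terms are $O(a^2)$. Put $Z=-\frac2n(\bn_ee-(\dv e)e)$. Then $|Z|\le Ca$, and $\dv Z-\dv_0Z=Z(\ln\bar J)=O(a^2)$. This proves \eqref{eq:divergence}.
\end{proof}

\subsection{A maximal estimate}
Equation \eqref{eq:divergence} says that $\varphi$ behaves like a martingale with an integrable drift. We exploit this by the pathwise form of Doob's inequality, which is due to Acciaio--Beiglb\"ock--Penkner--Schachermayer--Temme~\cite{ABPST}. The short computation is included.

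\begin{proof}[Proof of Theorem~\ref{thm:Einstein}]
Lemma~\ref{lem:Weyl} gives \eqref{eq:Weyl}. Fix $F$ and $y$ as above, and take $\tau\ge T$ with $\varepsilon(\tau)\le1$. On $\Omega\cap\{t\ge\tau\}$ put
\[
 \psi(t,v)=\varphi(t,v)-\varphi(\tau,v),\qquad
 \psi_\pm(t,v)=\max_{\tau\le s\le t}\bigl(\pm\psi(s,v)\bigr),\qquad
 \psi^*=\max\{\psi_+,\psi_-\}.
\]
For $s\le t$, the $\gamma_t$-norm of $d\varphi(s,\cdot)$ is at most $Ce^{-\frac{t-s}2}a(s,\cdot)\le Ca(t,\cdot)$, by \eqref{eq:slow}. Hence $\psi$ and $\psi_\pm$ are locally Lipschitz, and
\begin{equation}\label{eq:grad-max}
 |\bn\psi|+|\bn\psi_+|+|\bn\psi_-|\le Ca\qquad\text{almost everywhere}.
\end{equation}

For fixed $v$, the function $\psi_+$ increases only where $\psi=\psi_+$. Integration by parts gives $\int_\tau^t\psi_+\,\partial_s\psi\,ds=\psi_+\psi-\frac12\psi_+^2$, and so
\[
 \int_\tau^t(8\psi-4\psi_+)\,\partial_s\psi\,ds=\psi_+^2+(2\psi-\psi_+)^2\ge\psi_+^2.
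\]
We add the same inequality for $-\psi$. With $\Lambda=16\psi-4\psi_++4\psi_-$, the result is
\begin{equation}\label{eq:Doob}
 \psi^*(t,v)^2\le\int_\tau^t\Lambda\,\partial_s\psi\,ds,\qquad
 |\Lambda|\le20\psi^*,\qquad |\bn\Lambda|\le Ca.
\end{equation}

Fix $t_1>\tau$. For each $v$, define a measure on $[\tau,t_1]$ by
\[
 d\mu_v=|\partial_t\chi(t,v)|\,dt+\chi(t_1,v)\,\delta_{t_1}.
\]
Its mass is at most one, and it is carried by the times with $(t,v)\in\Omega$. For every integrable function $u$,
\begin{equation}\label{eq:mu}
 \int_\tau^{t_1}\chi u\,dt=\int\Bigl(\int_\tau^tu\,ds\Bigr)d\mu_v(t).
\end{equation}
Let $\mathcal M=\int_\Sigma\int(\psi^*)^2\,d\mu_v\,dv$. It is finite, because $\chi$ has compact support in $\Omega\cap\{t\le t_1\}$. By \eqref{eq:Doob}, \eqref{eq:mu} and \eqref{eq:divergence}, followed by an integration by parts on $\Sigma$,
\begin{align*}
 \mathcal M&\le\int_\tau^{t_1}\!\int_\Sigma\chi\Lambda\,\partial_t\psi\,dv\,dt
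 =\int_\tau^{t_1}\!\int_\Sigma\bigl(-Z(\chi\Lambda)+\chi\Lambda f\bigr)\,dv\,dt\\
 &\le C\int_\Sigma\int_\tau^{t_1}\Bigl(\chi a^2(1+\psi^*)+a\psi^*|\partial_t\chi|\Bigr)\,dt\,dv.
\end{align*}
The last line uses \eqref{eq:chi} and \eqref{eq:Doob}. Since $\psi^*$ is nondecreasing in $t$, \eqref{eq:mu} and \eqref{eq:epsilon} give
\[
 \int_\tau^{t_1}\chi a^2(1+\psi^*)\,dt\le\varepsilon(\tau)\int(1+\psi^*)\,d\mu_v,\qquad
 \int_\tau^{t_1}a\psi^*|\partial_t\chi|\,dt\le\varepsilon(\tau)^{\frac12}\int\psi^*\,d\mu_v.
\]
By Cauchy--Schwarz, $\mathcal M\le C\varepsilon(\tau)+C\varepsilon(\tau)^{\frac12}\mathcal M^{\frac12}$. Hence $\mathcal M\le C\varepsilon(\tau)$, with $C$ independent of $\tau$ and $t_1$.

For $v\in F$ we have $\mu_v=\delta_{t_1}$. Letting $t_1\to\infty$, we obtain
\[
 \int_F\sup_{t\ge\tau}|\varphi(t,v)-\varphi(\tau,v)|^2\,dv\le C\varepsilon(\tau)\longrightarrow0
 \qquad(\tau\to\infty).
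\]
Thus $\varphi(t,v)$ has a finite limit for almost every $v\in F$. Since $A\to0$, the quantity
\[
 h_t^{-1}(dy,dy)=\sinh^2t\,|\bn y|^2
\]
also converges. We apply this to the coordinate functions and their pairwise sums. It follows that $h_t^{-1}(v)$ converges for almost every $v\in F$. Its determinant relative to the round metric is $(\sinh^nt/J)^2$, which tends to $j^{-2}>0$. The limit is therefore positive definite. Hence $h_t(v)\to h_\infty(v)$ and $\sqrt{\det h_\infty}=j$. The sets $F$ cover almost all of $\RR$, and the proof is complete.
\end{proof}

\begin{remark}
Two questions are left open. First, Theorems~\ref{thm:AH} and~\ref{thm:Poisson} need only \eqref{eq:Ric}, whereas our proof of the convergence of $h_t$ uses the Einstein equation to control the derivatives of the curvature. We do not know whether $h_t$ converges under \eqref{eq:Ric} and maximal volume growth alone. Second, $h_\infty$ is attached to the base point $o$. Lemma~\ref{lem:base} shows that under a change of base point to $q$, its volume measure on $\partial X$ is multiplied by $e^{-nb(q)}$. This is the factor that the conformal change $e^{-2b(q)}h_\infty$ would produce, but we have not proved the corresponding law for $h_\infty$ itself.
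\end{remark}

\end{document}
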